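\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsfonts,amssymb,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\newcommand{\sect}[1]{\bigskip\begin{center}{\bf #1}\end{center}\nopagebreak}
\newcommand{\stat}[2]{\medskip\noindent{\bf #1} {\it #2}\par\medskip}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\par\medskip}
\begin{document}

\begin{center}
{\bf THE SKELETONS THAT PRESERVE RESIDUAL FINITENESS\\ IN RELATIVE ONE-RELATOR GROUPS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textsc{Abstract.} Let $G=\langle\x,H;R\rangle$ be a relative one-relator group, and let $W$ be the word left when the terms from $H$ are erased from $R$. Pride showed that when $W$ has the unique max-min property, $G$ is residually finite exactly when $H$ is. We find all cyclically reduced words $W$ for which this conclusion holds for every $H$ and $R$: they are those for which $\langle\x;W\rangle$ is torsion-free and residually finite (Theorem 1). For words that need not be reduced, we show that a unique minimum alone is enough (Theorem 2). Along the way we prove that an equation with non-trivial content over a finite group has a solution in a finite overgroup, as conjectured by Klyachko and Thom (Theorem 3). We also obtain a relative version of the residual finiteness of one-relator groups with torsion (Theorem 4).

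\medskip
\noindent\textit{2020 Mathematics Subject Classification.} Primary 20E26, 20F05; Secondary 20F70, 57M07.

\medskip
\noindent\textit{Key words and phrases.} Residual finiteness, relative presentation, one-relator group, equations over groups, 2-complex of groups, L\"uck approximation.

\sect{1 Introduction}

One-relator groups with torsion are residually finite \cite{Wise}, but torsion-free ones need not be \cite{BS}. We consider the relative form of the problem, in which generators and a single relation are adjoined to a given group.

Let $H$ be a group, let $F$ be the free group on a set $\x$, and let
$$R=x_1^{\varepsilon_1}h_1x_2^{\varepsilon_2}h_2\cdots x_r^{\varepsilon_r}h_r\qquad(r>0,\ x_i\in\x,\ \varepsilon_i=\pm1,\ h_i\in H).\eqno(1)$$
The quotient of $H*F$ by the normal closure of $R$ is written $G=\langle\x,H;R\rangle$. The {\it skeleton} of $R$ is the word
$$W=x_1^{\varepsilon_1}x_2^{\varepsilon_2}\cdots x_r^{\varepsilon_r},\eqno(2)$$
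taken without any cancellation. We put $\Gamma=\langle\x;W\rangle$. Let us say that $W$ {\it preserves residual finiteness} if, for every $H$ and every $R$ with skeleton $W$, the group $G$ is residually finite if and only if $H$ is.

The main theorem of Pride \cite{Pride} is that words with the {\it unique max-min property} preserve residual finiteness. For such words $\Gamma$ is free-by-cyclic. Later work gives other sufficient conditions for $G$ to be residually finite. Sapir and \v Spakulov\'a \cite{SS}, using \cite{BoS}, worked with a one-sided form of the max-min condition for ordinary one-relator groups. Einstein and Ng \cite{EN} treated $C'(1/6)$ quotients of free products of residually finite groups. When $H$ is free, $G$ is an ordinary one-relator group. It is then residually finite if it has negative immersions \cite{Linton} or, according to the recent preprints \cite{OA1,OA2}, if it has no Baumslag--Solitar subgroup. None of these results settles the following.

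\medskip
{\bf Question 1} Which words preserve residual finiteness?
\medskip

We answer this completely for cyclically reduced words, and indeed for a larger class. Call $W$ {\it partly reduced} if some letter occurring in $W$ occurs just as often in the cyclic reduction of $W$.

\stat{Theorem 1}{Let $W$ be cyclically reduced, or more generally partly reduced. Then $W$ preserves residual finiteness if and only if $\Gamma=\langle\x;W\rangle$ is torsion-free and residually finite. In that case $H\to G$ is always injective.}

Thus the relative problem reduces to the ordinary one. For example, granted \cite{OA1,OA2} (which we do not use), Theorem 1 applies whenever $\Gamma$ is torsion-free and has no Baumslag--Solitar subgroup.

Theorem 1 is false for arbitrary words (Remark 1), and we have no characterisation of the remaining words that preserve residual finiteness. We do have a sufficient condition, the existence of an {\it extremal letter} (\S2). It is implied by the {\it unique min property}, from which Pride deduced only asphericity. So the next result contains Theorem 1 of \cite{Pride}.

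\stat{Theorem 2}{If $W$ has an extremal letter, in particular if it has the unique min property, then $W$ preserves residual finiteness, and $H\to G$ is always injective.}

To prove Theorem 1 one must at least show that a finite $H$ survives in some finite quotient of $G$. This leads to a second question.

\medskip
{\bf Question 2} If $H$ is finite and $W\ne1$ in $F$, does the equation $R=1$ have a solution in a finite group containing $H$?
\medskip

A positive answer is the second part of a conjecture of Klyachko and Thom \cite{KT}, who proved it for $W\notin[F,[F,F]]$. The case $W\notin[F,F]$ is due to Gerstenhaber and Rothaus \cite{GR}. Nitsche and Thom \cite{NT} found a solution in a possibly infinite overgroup for all $W\neq1$, and recorded Question 2 as open.

\stat{Theorem 3}{If $H$ is finite and $W\ne1$ in $F$, then $H$ embeds in a finite quotient of $G$.}

When the relator is raised to a power, the residual finiteness of $\Gamma$ is no longer needed. The next theorem extends the theorem of Wise quoted above, which is used in its proof.

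\stat{Theorem 4}{Let $W$ be partly reduced and not a proper power in $F$, and let $n>1$. Then $\langle\x,H;R^n\rangle$ is residually finite if and only if $H$ is.}

Finally, the applications in \cite{Pride} to ordinary one-relator groups extend to all our words.

\stat{Theorem 5}{Suppose that $W$ is partly reduced with $\Gamma$ torsion-free and residually finite, or that $W$ has an extremal letter.

{\rm(i)} A one-relator group whose relator is obtained from $W$ by inserting arbitrary words in new letters is residually finite.

{\rm(ii)} If $K=\langle\mathbf y,z;S(\mathbf y,z)\rangle$ and $R$ has skeleton $W$, then $\langle\x,\mathbf y,H;S(\mathbf y,R)\rangle$ is residually finite if and only if both $H$ and $K$ are.}

For (i), take $H$ free in Theorem 1 or 2. For (ii), we argue as in \cite{Pride}: the group is $\langle\x,H*K;Rz^{-1}\rangle$, and $Rz^{-1}$ has skeleton $W$.

\sect{2 Conditions on the skeleton}

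Letters not occurring in $W$ contribute the same free factor to $G$ and to $\Gamma$, and free products of residually finite groups are residually finite. We therefore assume that $\x$ is finite. Let $\pi:G\to\Gamma$ be the map killing $H$, and let $N=\ker\pi$. The intersection of the finite index subgroups of $G$ is denoted by $\Res(G)$. Recall that for $W\ne1$ the group $\Gamma$ is torsion-free if and only if $W$ is not a proper power in $F$ \cite{LS}.

Let $\theta:F\to\Z$ be a homomorphism with $\theta(W)=0$, and put $\phi(j)=\theta(x_1^{\varepsilon_1}\cdots x_j^{\varepsilon_j})$. The {\it level} of the $j$th term of $W$ is $\phi(j-1)$ if $\varepsilon_j=1$, and $\phi(j)$ if $\varepsilon_j=-1$. A letter $e$ is {\it extremal} if, for some such $\theta$, the greatest level of an occurrence of $e^{\pm1}$ is attained by just one occurrence. Replacing $\theta$ by $-\theta$, we may equally use the least level.

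The unique min property asks for such a $\theta$, non-zero on every letter, for which $\phi$ attains its minimum on $\{1,\dots,r\}$ at a single point $k$, with $x_k\neq x_{k+1}$ (subscripts modulo $r$). The unique max-min property asks for the same at the maximum as well. In either case $x_k$ is extremal. Indeed, the $k$th term has least level among the occurrences of $x_k^{\pm1}$, and another occurrence at that level would also begin or end at the minimum.

We can dispose at once of the ``only if'' part of Theorem 1.

\stat{Lemma 1}{If $W\neq1$ in $F$ and $W$ preserves residual finiteness, then $\Gamma$ is torsion-free and residually finite.}

\pf Taking $H=1$ shows that $\Gamma$ is residually finite. Suppose $W=U^k$ in $F$ with $k>1$. Take the residually finite group $H=\langle h,s;\,shs^{-1}=h^k\rangle$ and $R=Wh^{-1}$, so that $G=H*_{h=U^k}F$. The element $h'=s^{-1}hs$ is not in $\langle h\rangle$, so $[h',U]\ne1$ in $G$. In a finite quotient, $h'$ and $h=(h')^k$ have the same order. Hence $h'$ becomes a power of $h$, and commutes with $U$. So $G$ is not residually finite.\eop

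\noindent{\bf Remark 1} With $H=\langle t\rangle$ and $R=x^{-1}txt^{-1}xtx^{-2}t^{-1}$, the group $G$ is Baumslag's non-cyclic group whose finite quotients are all cyclic \cite{B69}. Here $W=x^{-1}xxx^{-2}$ and $\Gamma$ is trivial. So Theorem 1 needs some restriction on cancellation.

\medskip
\noindent{\bf Remark 2} A word in $F''$ has no extremal letter, since its Fox derivatives vanish in $\Z[F/F']$. Theorem 1 covers many such words. One is $[[a,b],[c,d]]$, for which $\Gamma$ is residually finite by \cite{B83} and contains $\Z^2$.

\sect{3 A construction}

Let $\Omega$ be a right $\Gamma$-set. The 2-complex $X_\Omega$ has vertex set $\Omega$, an edge $(\omega,y)$ from $\omega$ to $\omega y$ for each $y\in\x$, and for each $\omega$ a 2-cell attached along the path from $\omega$ labelled $W$. As in \cite[\S3]{Pride}, we make it a 2-complex of groups by placing a copy of $H$ at every vertex. A path is then a pair $(\omega,w)$, with $w$ a word on $\x^{\pm1}\cup H$, and the defining paths are the $(\omega,R)$.

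For $\Omega=\Gamma$ we obtain the universal cover $\tilde X$ of the presentation complex of $\Gamma$. Paths $(\gamma,w)$ and $(\gamma,w')$ in this complex of groups are homotopic if and only if $w=w'$ in $G$, and its fundamental group is $N$. For a connected subcomplex $Z$ we write $\pi_1(Z,H)$ for its fundamental group as a complex of groups. The words ``simply connected'' always refer to the underlying complex.

An {\it expansion} of a 2-complex adds either

(I) a new vertex, and an edge joining it to an old vertex; or

(II) a new edge with old endpoints, and a 2-cell whose boundary traverses this edge exactly once and otherwise uses only old edges.

\noindent We write $Z\nearrow Y$ if $Y$ is obtained from $Z$ by a well-ordered sequence of expansions. The inclusion is then a homotopy equivalence, and the expansions lift to covers. Inside $\tilde X$, an expansion of type (I) adds the new vertex group to $\pi_1(Z,H)$ as a free factor, and one of type (II) leaves $\pi_1(Z,H)$ unchanged.

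The next lemma is proved by Magnus induction, in the manner of \cite{CL} and \cite{Howie}. Compare also \cite{CLQR}.

\stat{Lemma 2}{Let $Y$ be a connected 2-complex with one 2-cell, attached along a path $w$ whose cyclic reduction $w^\circ$ is not a proper power. Let $e$ be an edge of $w$ which $w$ and $w^\circ$ traverse equally often, and let $M$ be a subgraph not containing $e$. Then $\tilde M\nearrow\tilde Y$ for each component $\tilde M$ of the preimage of $M$ in the universal cover $\tilde Y$.}

\pf We use induction on the length of $w$ minus the number of its distinct vertices. Let $Y^0$ be the closure of the 2-cell.

Suppose $H^1(Y^0;\Z)=0$. Then the 1-skeleton of $Y^0$ has exactly one circuit, and $w^\circ$ runs round it once. So $w$ traverses $e$ once, and $Y$ is an expansion of type (II) of a graph containing $M$. Hence $\tilde Y$ is obtained by expansions from a tree containing the subtree $\tilde M$, and the result follows.

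Otherwise there is an epimorphism $\pi_1(Y^0)\to\Z$. It extends to $\pi_1(Y)$, of which $\pi_1(Y^0)$ is a free factor. Let $Y_\infty$ be the corresponding cover, and index the lifts $e_j,w_j$ of $e,w$ by the deck group $\Z$. Each $w_j$ has more vertices than $w$, since otherwise the cover would have a section over $Y^0$. The cyclic reduction of $w_j$ is a lift of $w^\circ$. It is therefore not a proper power, and it traverses each $e_i$ as often as $w_j$ does.

Let $e_{j+a}$ and $e_{j+b}$, with $a\le b$, be the lifts of $e$ in $w_j$ of least and greatest index. Let $A_j$ consist of all the vertices of $Y_\infty$, all the edges not lying over $e$, the edges $e_{j+a},\dots,e_{j+b}$, and the $j$th 2-cell. The graph $C_j=A_j\cap A_{j+1}$ omits the edge $e_{j+a}$ of $w_j$ and the edge $e_{j+1+b}$ of $w_{j+1}$. By induction, the universal cover of any component of $A_j$ or $A_{j+1}$ is obtained by expansions from any component of the preimage of $C_j$ in it. (For components which are graphs this is trivial.) In particular, the components of $C_j$ are $\pi_1$-injective on both sides.

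Each cell of $Y_\infty$ lies in $A_j$ for an interval of values of $j$. So $Y_\infty$ is homotopy equivalent to the graph of spaces formed by joining each $A_j$ to $A_{j+1}$ by $C_j\times[0,1]$. Call a component of the preimage of $A_j$ in $\tilde Y$, labelled by $j$, a {\it piece}. By Bass--Serre theory \cite{SW}, the pieces are simply connected, and they are the vertices of a tree whose edges are the components of the preimages of the $C_j$. The pieces containing a given cell span a subtree.

Root the tree at the piece over $A_0$ containing $\tilde M$. By induction this piece is obtained from $\tilde M$ by expansions. Now add the other pieces one at a time, in order of distance from the root. Each meets the union of the earlier ones exactly in the component over some $C_j$ which joins it to its parent. So each is added by expansions.\eop

For the rest of this section, $W$ is partly reduced and not a proper power in $F$, and $x$ is a letter of $W$ none of whose occurrences cancels. Applying Lemma 2 to the presentation complex, with $M$ its vertex, gives:

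\stat{Lemma 3}{$N$ is the free product of conjugates $H_v$ of the vertex groups of $\tilde X$, one for each $v\in\Gamma$. In particular $H\to G$ is injective.}

The group $\Gamma$ is locally indicable \cite{Br,Howie}, so it has a Conradian left-invariant order $<$ (see \cite[\S2]{Gr}). Fix one. Define a right-invariant order $\prec$ by declaring $\gamma\prec\gamma'$ when $\gamma^{-1}<\gamma'^{-1}$.

No non-empty proper subword of a cyclically reduced relator is trivial in the group it defines \cite{Wei}. By the choice of $x$, it follows that the boundary of a 2-cell of $\tilde X$ traverses no $x$-edge twice. Thus there is a finite non-empty set $\Sigma\subset\Gamma$ such that the 2-cell at $\gamma$ traverses precisely the $x$-edges $(\gamma s,x)$, $s\in\Sigma$, once each.

\stat{Lemma 4}{For every finite $S\subset\Gamma$ there is a subcomplex $Z$ of $\tilde X$ such that:

{\rm(i)} no 2-cell of $Z$ passes through a vertex in $S$;

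{\rm(ii)} $Z\nearrow\tilde X$ by expansions of type {\rm(II)};

{\rm(iii)} the edges outside $Z$ are the $(\gamma,x)$ with $\gamma$ in some set well-ordered by $\prec$.}

\pf Let $p(\gamma)$ be the $\prec$-greatest element of $\gamma\Sigma$, and call $(p(\gamma),x)$ the {\it pivot} of the 2-cell at $\gamma$. Since $\prec$ is right-invariant, $p$ is strictly increasing. The 2-cells traversing this pivot are those at $f_s(\gamma)=p(\gamma)s^{-1}$, $s\in\Sigma$. Each $f_s$ is increasing, and $f_s(\gamma)\succeq\gamma$.

Let $T_0$ be the finite set of $\gamma$ whose 2-cell passes through $S$. Let $T$ be the closure of $T_0$ under the $f_s$. Deleting factors from a composite $f_{s_1}\cdots f_{s_k}$ cannot increase its value at any point. By Higman's lemma \cite{H52}, in any infinite sequence of words on $\Sigma$ some word is a subsequence of a later one. Hence $T$ has no infinite descending sequence, and so $T$ and $p(T)$ are well-ordered.

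Form $Z$ by removing the 2-cells at the points of $T$, together with their pivots. It is a subcomplex because $T$ is closed under the $f_s$. Put the 2-cells back in increasing order. The pivot of each is new, and any other pivot on its boundary belongs to an earlier 2-cell. So each step is an expansion of type (II).\eop

\sect{4 Proof of Theorem 3}

Here $W$ is any word which is non-trivial in $F$. As in \cite{NT}, we lift the equation to a cover with trivial second homology. The new point is that this cover can be chosen to be infinite cyclic over a finite complex, and that the lifted system then has a periodic solution over a finite field.

\stat{Lemma 5}{There is a right $\Gamma$-set $\Omega$ with $H_2(X_\Omega)=0$ which admits a free action of $\Z$, commuting with $\Gamma$ and having finitely many orbits.}

\pf We use a series of the kind introduced in \cite{Agol}. Put $\Gamma_0=\Gamma$ and
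$$\Gamma_{i+1}=\bigcap_\varphi\varphi^{-1}(2\Z),\qquad\Gamma_i^*=\bigcap_\varphi\ker\varphi,$$
where $\varphi$ runs over the homomorphisms $\Gamma_i\to\Z$. These subgroups are normal in $\Gamma$, and each $\Gamma_i$ has finite index. Let $F_i$ be the preimage of $\Gamma_i$ in $F$.

Suppose $W\in[F_i,F_i]$ for all $i$. Then every homomorphism $F_i\to\Z$ factors through $\Gamma_i$, so $F_{i+1}=[F_i,F_i]F_i^2$. As $F$ is residually a finite 2-group, $\bigcap F_i=1$, contradicting $W\ne1$. So we may fix $i$ with $W\notin[F_i,F_i]$. This says that the path $W$ is a non-zero 1-cycle in the Cayley graph of $\Gamma/\Gamma_i$. Hence some Fox derivative of $W$ is non-zero in $\Z[\Gamma/\Gamma_i]$, and therefore in $\Z\Lambda$, where $\Lambda=\Gamma/\Gamma_i^*$.

The group $\Lambda$ is locally indicable. To see this, let $L\le\Gamma$ have non-trivial image in $\Lambda$, and take the greatest $j\le i$ with $L\le\Gamma_j$. Some $\varphi:\Gamma_j\to\Z$ is non-zero on $L$, and every such $\varphi$ vanishes on $\Gamma_i^*$. So $\Z\Lambda$ has no zero divisors \cite{H40}, and the boundary map $C_2(X_\Lambda)\to C_1(X_\Lambda)$ is injective.

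Now $A=\Gamma_i/\Gamma_i^*$ is free abelian of finite rank, and has finite index in $\Lambda$. The boundary map is an injection of finitely generated free $\Z A$-modules, so it has a non-zero minor of maximal size. Choose $\psi:A\to\Z$ for which this minor stays non-zero in $\Z[\Z]$. Let $\Omega$ be the quotient of $\Z\times\Lambda$ by the relations $(k+\psi(a),\lambda)\sim(k,a\lambda)$, $a\in A$. The boundary matrix of $X_\Omega$ over $\Z[\Z]$ is the image under $\psi$ of that of $X_\Lambda$, so it is injective.\eop

We need the following theorem of Hrushovski \cite{Hr}, in the form proved by Varshavsky \cite{Va}. {\it Let $c_1,c_2:E\to Z$ be dominant morphisms of irreducible schemes of finite type over $\overline{\mathbb F}_q$, with $Z$ defined over $\mathbb F_q$. For all large $l$ there is a point $z\in E(\overline{\mathbb F}_q)$ with $c_2(z)=\mathrm{Fr}^l(c_1(z))$, where $\mathrm{Fr}$ is the $q$-power Frobenius map.} Similar uses of it appear in \cite{BoS} and, closest to the next lemma, in \cite[\S7]{OPS}.

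\stat{Lemma 6}{Let $Y$ be an affine scheme of finite type over $\Z$, and $C$ a closed subscheme of $Y\times Y$. Call a sequence of points of $Y$ a chain if each consecutive pair lies in $C$. If there are arbitrarily long chains over $\mathbb C$, then there is a periodic bi-infinite chain over some finite field.}

\pf Let $B$ be the coordinate ring over $\overline\Q$ of the scheme of bi-infinite chains. It is countable, and it is non-zero, being a direct limit of the non-zero coordinate rings for finite chains. Identifying prime ideals with their characteristic functions makes $\mathrm{Spec}\,B$ a non-empty closed subset of $\{0,1\}^B$. The shift is a homeomorphism of this compact metrizable space, so it has an invariant Borel probability measure.

The projection $\mathrm{Spec}\,B\to Y_{\overline\Q}$ to the $0$th term has closed fibres and countable image. So some fibre has positive measure, and therefore meets its $k$th shift for some $k\geq1$. Thus there is a prime of $B$ whose $0$th and $k$th projections are the same scheme point of $Y_{\overline\Q}$. Let $Z$ be the closure of that point. Let $E$ be the closure of the image of the prime in the scheme of chains $(z_0,\dots,z_k)$. Then $Z$ and $E$ are irreducible, and $z_0,z_k:E\to Z$ are dominant.

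These data are defined over a number field. Geometric irreducibility and dominance survive reduction modulo all but finitely many of its primes \cite[9.6.1, 9.7.7]{EGA}. By the theorem above, there is a chain $(z_0,\dots,z_k)$ over a finite field with $z_k=\mathrm{Fr}^l(z_0)$. Since $C$ is defined over the prime field, we can continue it in both directions by the rule $z_{j+k}=\mathrm{Fr}^l(z_j)$. The resulting chain is periodic.\eop

We can now prove Theorem 3. Represent $H$ faithfully by $m\times m$ permutation matrices, and take $\Omega$ from Lemma 5. Introduce an unknown $U(\omega,y)\in\GL_m$ for each edge of $X_\Omega$. Each defining path $(\omega,R)$ gives an equation in these unknowns, with coefficients in $H$.

The exponent-sum vectors of the equations are the boundaries of the 2-cells, so they are linearly independent. By \cite{GR}, a finite system with this property and with coefficients in the unitary group $\mathrm U(m)$ is solvable in $\mathrm U(m)$. So every finite subsystem has a solution over $\mathbb C$.

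Use the action of $\Z$ to arrange the unknowns as a bi-infinite sequence of finite tuples of matrices. The equations are defined over the integers, are invariant under the shift, and involve boundedly many consecutive terms. Taking blocks of consecutive terms as the points of $Y$, we are in the situation of Lemma 6. So there is a solution over a finite field $\mathbb F$ which is invariant under $l\Z$ for some $l\ge1$. The rules
$$(\omega,\xi)\,y=(\omega y,\ \xi\,U(\omega,y)),\qquad(\omega,\xi)\,h=(\omega,\xi h)$$
then define an action of $G$ on the finite set $(\Omega/l\Z)\times\mathbb F^m$, and $H$ acts faithfully. This proves Theorem 3.

Applying it to the finite quotients of a residually finite $H$, we obtain:
$$\textit{if $W\neq1$ in $F$ and $H$ is residually finite, then }H\cap\Res(G)=1.\eqno(3)$$

\sect{5 Proof of Theorems 1 and 4}

In this section $W$ is partly reduced and not a proper power in $F$, and $x$, $\Sigma$, $<$, $\prec$ are as in \S3. We show that certain derivations must vanish on $\Res(G)$, and then that a non-trivial $\Res(G)$ would be detected by one of them.

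For a matrix $M$ over a rational group ring $\Q\Delta$, let $\rk_\Delta M$ be its von Neumann rank. This is unchanged on passing to a group containing $\Delta$. We use the following results.

\smallskip
(a) {\it If $\Delta$ is finitely generated and $\Delta_1\ge\Delta_2\ge\cdots$ are normal subgroups of finite index with trivial intersection, then $\rk_\Delta M$ is the limit of the rank of $M$ on $\Q[\Delta/\Delta_i]$ divided by $[\Delta:\Delta_i]$} \cite{Luck}.

\smallskip
(b) {\it If $\Delta$ is locally indicable, then $\Q\Delta$ embeds in a Hughes-free division ring $\D(\Delta)$, and $\rk_\Delta$ is the rank over $\D(\Delta)$} \cite{JL}.

\smallskip
(c) {\it Let $\Q((\Gamma))$ be the space of formal series on $\Gamma$ whose support is well-ordered by $<$. The action of $\Q\Gamma$ on it by left multiplication extends to an action of $\D(\Gamma)$} \cite[Theorem 8.1, Corollary 8.3]{Gr}. The construction is due to Dubrovin; see also \cite[\S2.3]{JLi}.

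\smallskip
(d) {\it If $\Delta$ is residually torsion-free nilpotent, then no homomorphism from $\Q\Delta$ to a division ring gives a matrix larger rank than it has over $\D(\Delta)$} \cite{J}.

\smallskip
Both theorems will follow from the case where this condition holds:

\smallskip
$(*)$ {\it The map $\pi$ factors through a finitely generated residually finite quotient $\Delta$ of $G$, which has a normal subgroup $\Delta_0$ of finite index such that $\rk_\Gamma M\le\rk_{\Delta_0}M$ for all matrices $M$ over $\Q\Delta_0$.}

\smallskip
\noindent Here $\rk_\Gamma M$ means the rank of the image of $M$ over $\Q\Gamma$. Note that $(*)$ gives $\Res(G)\le N$.

\stat{Lemma 7}{Assume $(*)$, and let $K$ be a finite quotient of $G$ through which $G\to\Delta/\Delta_0$ factors. Let $G$ act diagonally on $V=\Q K\otimes\Q((\Gamma))$. Then every derivation $\delta:G\to V$ which vanishes on $H$ vanishes on $\Res(G)$.}

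\pf For $u\in H*F$ let $\nabla u=(\partial u/\partial y)_{y\in\x}$ be the row of Fox derivatives, the elements of $H$ being treated as constants. Thus $\nabla(uv)=\nabla u+u\nabla v$ and $\nabla h=0$, and $\delta(u)=\sum_y(\partial u/\partial y)\,\delta(y)$. Let $w\in H*F$ represent an element of $\Res(G)$.

For a finite quotient $\Lambda$ of $G$, the rule $u\mapsto(\nabla u,u)$ defines a homomorphism
$$G\longrightarrow\big((\Q\Lambda)^{\x}/\,\Q\Lambda\cdot\nabla R\big)\rtimes\Lambda.$$
Its image is finitely generated and virtually abelian, hence residually finite. So it kills $w$, that is,
$$\nabla w\in\Q\Lambda\cdot\nabla R.\eqno(4)$$

Let $k=|K|$. Send $u\in G$ to the $k\times k$ matrix over $\Q\Delta$ whose entry in position $(u\kappa,\kappa)$ is the image of $u$, for each $\kappa\in K$, and whose other entries are zero. This turns $\nabla R$ and $\nabla w$ into matrices $A$ and $B$, each with $k$ rows. Let $M$ be the matrix formed by $A$ above $B$.

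Given a finite quotient $\bar\Delta$ of $\Delta$, apply (4) to the image $\Lambda$ of $G$ in $K\times\bar\Delta$. It shows that $B$ is a left multiple of $A$ over $\Q\bar\Delta$. Hence $\rk_\Delta M\le k$, by (a). For each $\kappa\in K$ choose $\tau_\kappa\in\Delta$ with the same image as $\kappa$ in $\Delta/\Delta_0$. Since $\tau_{u\kappa}^{-1}u\tau_\kappa\in\Delta_0$, multiplying $M$ on both sides by invertible diagonal matrices makes it a matrix over $\Q\Delta_0$. So $(*)$ gives $\rk_\Gamma M\le k$.

We now pass to $\D(\Gamma)$, and regard $V$ as $\Q((\Gamma))^k$, using (b) and (c). We claim that $A$ has rank $k$. Write $\partial R/\partial x=\sum_{s\in\Sigma}\pm g_s$, where $g_s\in G$ and $\pi(g_s)=s$. Let $c=\sum c_\gamma\otimes\gamma^{-1}$ be a non-zero element of $V$, and let $\gamma_0$ be $\prec$-least with $c_{\gamma_0}\ne0$. Let $\beta$ be the $\prec$-least element of $\gamma_0\Sigma^{-1}$. Then $\beta s\preceq\gamma_0$ for all $s\in\Sigma$, with equality exactly once. So the coefficient $\sum_s\pm g_sc_{\beta s}$ of $\beta^{-1}$ in $(\partial R/\partial x)c$ is non-zero. Thus the square block of $A$ belonging to $x$ acts injectively on $V$. It is therefore invertible over $\D(\Gamma)$, as claimed.

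It follows that $B$ is a left multiple of $A$ over $\D(\Gamma)$. Since $A$ annihilates the column $(\delta(y))_{y\in\x}$, so does $B$. That is, $\delta(w)=0$.\eop

\stat{Lemma 8}{If $H$ is residually finite and $(*)$ holds, then $G$ is residually finite.}

\pf Suppose $1\ne g\in\Res(G)$. Then $g\in N$, so by Lemma 3 there is a finite set $S\subset\Gamma$ with $g\in\mathop{\ast}_{v\in S}H_v$. Call a closed path in $\tilde X$ {\it essential} if it is not null-homotopic after the vertex groups outside $S$ have been killed. By Lemma 3, the paths representing $g$ are essential.

Take $Z$ from Lemma 4. It is simply connected, and $\pi_1(Z,H)=N$. Let $E$ be the set of edges of $Z$ having an endpoint in $S$. None of them lies on a 2-cell of $Z$. Since $g$ is represented by a path in $Z$, there are essential closed paths $(\gamma,w)$ in $Z$ with $w\in\Res(G)$. Choose one, with any base point, which traverses edges of $E$ as few times as possible.

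This path traverses some $f\in E$. For otherwise it lies in a component of the complex obtained by deleting the edges of $E$ from $Z$. If the component is a vertex of $S$, then $w=1$ by (3). Any other component is simply connected, because $Z$ is, and has no vertex in $S$. In both cases the path would not be essential.

To each traversal of $f$ attach the element of $G$ given by the initial segment of $w$ which ends just before the traversal, if it is forwards, or just after it, if it is backwards. Call these elements $q_1,\dots,q_l$. We claim that they are distinct modulo $\Res(G)$. If two of them agree, then the path of $w$ in the Cayley graph of $G/\Res(G)$ uses twice the same edge lying over $f$. Up to cyclic permutation and inversion, our path then has the form $f\alpha f\beta$ or $f\alpha f^{-1}\beta$. In the first case $f\alpha$ and $f\beta$, and in the second case $\alpha$ and $\beta$, are closed paths with labels in $\Res(G)$. One of the two must be essential, and both have fewer traversals of $E$. This contradiction proves the claim.

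Choose a finite quotient $K$ of $G$ in which $q_1,\dots,q_l$ remain distinct, and through which $G\to\Delta/\Delta_0$ factors. Any function $c$ from the edges of $\tilde X$ to $\Q K$ extends to paths by the rules
$$c(\beta,h)=0,\qquad c(\beta,uv)=c(\beta,u)+u\,c(\beta\pi(u),v).$$
Let $c(f)=1$, and let $c$ be zero on the other edges of $Z$. Then $c$ vanishes on the defining paths of $Z$, as these avoid $f$. Now go through the expansions of Lemma 4(ii) in order. At each one there is a unique value on the new edge which makes $c$ vanish on the new defining path. In this way we get $c(\beta,R)=0$ for all $\beta\in\Gamma$. By Lemma 4(iii), the series
$$\delta(u)=\sum_{\beta\in\Gamma}c(\beta,u)\otimes\beta^{-1}$$
lies in $V$ for $u\in\x$, and hence for all $u$. The rules above say that $\delta$ is a derivation vanishing on $H$, and it is defined on $G$ because $\delta(R)=0$. But the coefficient of $\gamma^{-1}$ in $\delta(w)$ is $c(\gamma,w)=\sum_i\pm q_i$, which is non-zero in $\Q K$. This contradicts Lemma 7.\eop

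To finish the proof of Theorem 1, suppose that $\Gamma$ is torsion-free and residually finite. Then $(*)$ holds with $\Delta=\Delta_0=\Gamma$. By Lemma 8, $G$ is residually finite if $H$ is. By Lemma 3, $H$ embeds in $G$, which gives the converse. The other half of the theorem is Lemma 1.

For Theorem 4, note that
$$\langle\x,H;R^n\rangle\cong\langle\x,\ H*\langle z;z^n\rangle;\ Rz^{-1}\rangle,$$
and that the new relator has skeleton $W$. Killing $H$ and sending $z$ to $W$ shows that the map to $\Gamma$ factors through $\Delta=\langle\x;W^n\rangle$. By Wise \cite{Wise}, $\Delta$ is virtually special. It therefore has a normal subgroup $\Delta_0$ of finite index which embeds in a right-angled Artin group \cite{HW}, and which is thus residually torsion-free nilpotent \cite{DK}. So $(*)$ holds, by (b) and (d). Theorem 4 now follows from Lemmas 3 and 8.

\sect{6 Proof of Theorem 2}

We embed $G$ in a mapping torus and apply the theorem of Borisov and Sapir \cite{BoS}: {\it an ascending HNN extension of a finitely generated free group is residually finite.} Our endomorphism need not be injective, so we first bound the growth of its kernels independently of $H$.

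Let $L=H*F_n$, where $F_n$ is free of finite rank $n$, and let $\psi$ be an endomorphism of $L$ which is the identity on $H$.

\stat{Lemma 9}{$\psi$ is injective on $\psi^{2n+1}(L)$.}

\pf Consider a subgroup $J=A_1*\dots*A_k*F_j$ of $L$, where each $A_i$ is non-trivial and conjugate into $H$. Call $k+2j$ the complexity of this decomposition. We show that $\psi(J)$ has such a decomposition of no greater complexity, and of smaller complexity if $\psi$ is not injective on $J$. This suffices, since $L$ has complexity at most $2n+1$ and the groups $\psi^i(L)$ decrease.

The argument is by folding \cite{BF}. Let $L$ act on its Bass--Serre tree, with trivial edge stabilisers and with vertex stabilisers the conjugates of $H$. Represent $J$ by a finite graph of groups with trivial edge groups, first Betti number $j$, and non-trivial vertex groups $A_1,\dots,A_k$. The map $\psi$ is injective on each $A_i$ and sends it into a conjugate of $H$. After subdivision we get a $\psi$-equivariant map of trees taking each edge to an edge or a vertex.

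If an edge is mapped to a vertex, collapse its orbit. If two edges at a vertex have the same image, fold them equivariantly. Two such edges lie in different orbits, because $\psi$ is injective on vertex groups and the target has trivial edge stabilisers and no inversions. After either move, replace the new vertex group by its image in $L$. Each move reduces the number of edges in the quotient graph, and induces an epimorphism of fundamental groups through which $\psi|_J$ factors.

A move merges two vertices of the tree. If these have distinct images in the quotient graph and one has trivial group, then the epimorphism is an isomorphism, and $j,k$ do not change. If they have distinct images and both groups are non-trivial, then $k$ drops by one. If they have the same image, then $j$ drops by one and $k$ rises by at most one. When no move is possible the map of trees is an embedding, and the graph of groups is a decomposition of $\psi(J)$.\eop

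\stat{Lemma 10}{$H$ embeds in $T=\langle L,\tau;\ \tau w\tau^{-1}=\psi(w)\ (w\in L)\rangle$, and $T$ is residually finite if $H$ is.}

\pf The group $T$ is an extension, by $\langle\tau\rangle$, of the direct limit of $L\stackrel{\psi}{\to}L\stackrel{\psi}{\to}\cdots$. By Lemma 9, an element $w\in L$ is trivial in $T$ if and only if $\psi^{2n+1}(w)=1$. In particular $H$ embeds.

Suppose $H$ is finite. Then $T$ is an ascending HNN extension of the finitely generated virtually free group $J=\psi^{2n+1}(L)$. Choose a fully invariant free subgroup $J_0$ of finite index in $J$. Then $\langle J_0,\tau\rangle$ has finite index in $T$ and is an ascending HNN extension of $J_0$. So $T$ is residually finite by \cite{BoS}.

Now let $H$ be residually finite. Elements with non-zero exponent sum in $\tau$ survive in finite cyclic quotients. Any other non-trivial element is conjugate to some $w\in L$ with $\psi^{2n+1}(w)\ne1$. Choose a finite quotient $\bar H$ of $H$ such that $\psi^{2n+1}(w)$ survives in $\bar H*F_n$. The map $\psi$ induces an endomorphism of $\bar H*F_n$. By Lemma 9 for $\bar H$, the element $w$ survives in its mapping torus, which is a residually finite quotient of $T$.\eop

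Let $e$ be an extremal letter of $W$ with respect to $\theta$. In $G*\langle t\rangle$ put $y'=yt^{-\theta(y)}$ for $y\in\x$. Let $B$ be the free product of $H$ and the free group on the $y'$ with $y\ne e$, and write $e_i=t^ie't^{-i}$. In these generators, $R$ is a product of conjugates of elements of $B$ by powers of $t$, and of terms $e_i^{\pm1}$, one for each occurrence of $e^{\pm1}$ at level $i$. Conjugating by a power of $t$, we may assume that these indices lie in $\{0,\dots,m\}$ with $m\ge1$, and that $m$ occurs exactly once. The relation then takes the form
$$e_m=u(t),$$
where $u(t)$ is a word in $e_0,\dots,e_{m-1}$ and elements $t^ibt^{-i}$ ($b\in B$, $i\in\Z$).

We adapt a device from \cite[\S4]{Pride}. Let $L$ be the free product of $B$ and the free group on symbols $s,e_0,\dots,e_{m-1}$. Let $\psi$ fix $B$ and $s$, and put
$$\psi(e_i)=s^{-1}e_{i+1}s\quad(i<m-1),\qquad\psi(e_{m-1})=s^{-1}u(s)s.$$
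Form $T$ as in Lemma 10. In $T$ the element $\tau$ commutes with $B$ and $s$. Hence $t\mapsto s\tau$, $e'\mapsto e_0$, $b\mapsto b$ defines a homomorphism $G*\langle t\rangle\to T$. It has a left inverse, given by $s\mapsto t$, $\tau\mapsto1$, $e_i\mapsto t^ie't^{-i}$, $b\mapsto b$. So $G$ embeds in $T$, compatibly with the maps from $H$, and Theorem 2 follows from Lemma 10.

\renewcommand{\refname}{\normalsize\centerline{\bf References}}
\end{document}
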